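\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}\newcommand{\ri}{{\rm i}}
\newcommand{\cN}{\mathcal N}\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Elo}{E_{\rm lo}}\newcommand{\Ehi}{E_{\rm hi}}
\newcommand{\tn}[1]{[\![#1]\!]}
\DeclareMathOperator{\avg}{avg}\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Standing Waves on a Vortex Sheet]{Bifurcation of Standing Waves on a Vortex Sheet with Surface Tension}
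\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of smooth standing waves on the interface between two infinitely deep ideal fluids with surface tension. Without gravity and shear the problem has no tunable frequency parameter and an infinite dimensional kernel. In this case we obtain standing waves for every Atwood number except one explicit pair of values. This includes the vortex sheet between fluids of equal density, for which such waves were computed by Ambrose and Wilkening, and pure capillary waves on deep water. We also treat almost every admissible shear at equal densities, and almost every admissible value of gravity at any density ratio. The waves exist for a set of amplitudes whose complement in $(0,\eps)$ has measure smaller than any prescribed power of $\eps$.
\end{abstract}
\maketitle

\section{Introduction}

The vortex sheet with surface tension is the basic model for the interface between two immiscible ideal fluids. Let the fluids occupy the regions $\pm(y-\eta(t,x))>0$, where $x\in\T=\R/2\pi\Z$, and have densities $\rho_\pm\ge0$ with $\rho_++\rho_-=1$. The velocity potentials $\phi_\pm$ are harmonic, $\phi_\pm\mp Ux$ is periodic in $x$, and $\nabla\phi_\pm\to(\pm U,0)$ as $y\to\pm\infty$. With the surface tension scaled to $1$, the conditions on $y=\eta$ are
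\begin{equation}\label{VS}
\begin{gathered}
\eta_t+\eta_x\pa_x\phi_\pm=\pa_y\phi_\pm,\\
\rho_-\big(\pa_t\phi_-+\tfrac12|\nabla\phi_-|^2\big)-\rho_+\big(\pa_t\phi_++\tfrac12|\nabla\phi_+|^2\big)+g\eta
=\pa_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)+C(t).
\end{gathered}
\end{equation}
The parameters are the Atwood number $A=\rho_--\rho_+\in[-1,1]$, the shear $U$, and the reduced gravity $g$. For $A=1$ these are the water wave equations. See \cite{Am,La2} for the initial value problem.

Here we seek standing waves, that is, solutions which are periodic in time and are not of permanent form in any moving frame. For fluids of equal density, Ambrose and Wilkening \cite{AW} computed families of such solutions bifurcating from the flat sheet. The computations were later repeated for a model equation \cite{AKV}. To our knowledge no existence proof has been given. The known rigorous constructions of periodic motions of two fluids with surface tension concern travelling or rotating waves \cite{AAW,ASW,MRS}, where no small divisors occur.

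More is known for one fluid. Standing gravity waves were constructed by Plotnikov and Toland \cite{PT} in finite depth, and by Iooss, Plotnikov and Toland \cite{IPT} in infinite depth. The closest earlier result is due to Alazard and Baldi \cite{AB}. They construct gravity--capillary standing waves when $g>0$ and the ratio of surface tension to gravity is a Diophantine irrational number, with one exception. The kernel of the linearization is then one dimensional. Formal expansions go back to Concus \cite{Co}, and quasi-periodic standing waves are obtained in \cite{BM,BBHM} by varying the surface tension or the depth. These theorems do not cover pure capillary waves on deep water. In that case there is no parameter left to vary, and the kernel is infinite dimensional.

\subsection{Linear standing waves}
We always assume $AU=0$. The dispersion relation of the flat interface is then
\[
\Om_k^2=|k|^3-U^2k^2+g|k|,\qquad k\in\Z\setminus\{0\}.
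\]
We assume $\Om_1^2>0$, and look for interfaces $\eta(\om t,x)$ with $\om$ near $\Om_1>0$ and $\eta$ defined on $\T^2$. From now on $t$ is the rescaled time.

We call $j=(l,k)\in\Z^2$ the \emph{site} of the function $e^{\ri(lt+kx)}$, and write $\la j\ra=(1+|j|^2)^{1/2}$. A site with $k\ne0$ is \emph{resonant} if the divisor
\begin{equation}\label{div}
\delta(l,k)=\Om_1^2l^2-\Om_k^2=(l^2-|k|^3)+g(l^2-|k|)-U^2(l^2-k^2)
\end{equation}
vanishes. For $U=g=0$ the resonant sites are $(\pm n^3,\pm n^2)$, $n\ge1$.

Let $X$ be the space of real functions on $\T^2$ with zero mean in $x$ which satisfy $\eta(t+\pi,x+\pi)=\eta(t,x)$ and
\begin{equation}\label{sym}
\begin{aligned}
&\eta(-t,x)=\eta(t,-x)=\eta(t,x)&&\text{if }U=0,\\
&\eta(\pi-t,x)=\eta(t,\pi-x)=-\eta(t,x)&&\text{if }A=0.
\end{aligned}
\end{equation}
These are symmetries of \eqref{VS}. Each pair $(|l|,|k|)$ contributes at most one basis function to $X$, and $e_1=\cos t\cos x$ belongs to $X$.

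\subsection{The Bifurcation Problem}
We ask whether the linear wave $\eps e_1$ can be corrected to an exact solution. We consider three cases:
\begin{itemize}
\item[(a)] $U=g=0$ and $A^2\ne 209/1609$;
\item[(b)] $U=0$, $A\in[-1,1]$ is arbitrary, and $g$ lies in a subset of $(-1,\infty)$ of full measure, which depends on $A$;
\item[(c)] $A=g=0$, and $U$ lies in a subset of $(-1,1)$ of full measure.
\end{itemize}
The sets in (b) and (c) are described in \S\ref{S:amp}. Our main result is as follows.

\begin{theorem}\label{T:main}
Assume (a), (b) or (c). There is $\om_2\neq0$ such that for all $q,s\in\mathbb N$ there are $\eps_0,C>0$ and a set $\cG\subset(0,\eps_0]$ with
\[
\big|(0,\eps_1]\setminus\cG\big|\le C\eps_1^q\qquad\text{for all }\eps_1\le\eps_0
\]
and the following property. For $\eps\in\cG$ and $\om^2=\Om_1^2+\om_2\eps^2$, problem \eqref{VS} has a $2\pi/\om$-periodic solution whose interface $\eta\in X\cap C^\infty(\T^2)$ satisfies
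\[
\|\eta-\eps\cos t\cos x\|_{H^s(\T^2)}\le C\eps^2 .
\]
In case (a), $\om_2=-(13+4A^2)/32$.
\end{theorem}

If $U=0$, both fluids are at rest at $t=0$ and $t=\pi$. If $A=0$, the interface is flat at $t=\pm\pi/2$. For $A=U=0$ the solutions therefore alternate between rest states and flat states at quarter periods, like the waves computed in \cite{AW}. Case (a) with $A=1$ gives pure capillary standing waves on deep water. Case (b) with $A=1$ and $g>0$ is the situation of \cite{AB}.

We make no claim for the two Atwood numbers excluded in (a), for $AU\ne0$, or for large amplitudes.

\subsection{The Structure of the Paper}
In \S\ref{S:formal} we write \eqref{VS} as a scalar variational problem and derive the amplitude equations. In \S\ref{S:LS} we state three hypotheses on the divisors and the amplitude equations, and use a Lyapunov--Schmidt decomposition to invert the linearization at low frequencies. It is an established technique to make a solution of the amplitude equations non-degenerate by a reversibility constraint and then prove its persistence; see \cite{IPT}, or \cite{DU} for periodic Schr\"odinger equations.

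High frequencies are treated in \S\ref{S:high}. The changes of variables and the conjugation by operators of order $1/2$ used there follow \cite{AB,BM}. In \S\ref{S:pers} we join the two partial inverses and run a truncated Newton scheme in the tradition of \cite{CW,Bo}. The scheme needs no tame estimates. It uses only the analyticity of the equation and the fact that the inverse enlarges frequencies by at most a fixed factor, up to a small error. In \S\ref{S:amp} we verify the hypotheses in the cases (a)--(c).

\section{Formal Asymptotics}\label{S:formal}

We write $\la\cdot,\cdot\ra$ for the $L^2(\T^2)$ product with normalized measure, $\|\cdot\|_r$ for the norm of $H^r=H^r(\T^2)$, and $D=-\ri\pa_x$. The projection onto functions with zero $x$-mean is $\pi_0$. The projection onto the sites $|j|\le N$ is $\Pi_N$, and $\Pi_N^\perp=I-\Pi_N$.

Let $G(\eta)$ be the Dirichlet--Neumann operator of the region $y<\eta$. Let $\cN(\eta)$ be its inverse on functions of zero mean, extended by zero on constants. Put $\cN_\pm=\cN(\mp\eta)$ and $\nu_\pm=\om\eta_t\pm U\eta_x$. The kinematic conditions in \eqref{VS} determine $\phi_\pm$ from $\eta$, up to functions of $t$. The action is
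\begin{equation}\label{action}
\Phi(\eta,\om)=\tfrac12\sum_\pm\rho_\pm\la\nu_\pm,\cN_\pm\nu_\pm\ra-\avg\Big(\sqrt{1+\eta_x^2}+\tfrac g2\eta^2\Big),\qquad \eta=\pi_0\eta .
\end{equation}
We set $F=\nabla_\eta\Phi$ and $L=\pa_\eta F$. The functional $\Phi$ is invariant under translations of $\T^2$ and under the symmetries defining $X$. Hence $F$ maps $X$ into $X$, and for $\eta\in X$ the symmetric operator $L$ commutes with the orthogonal projection $P_X$ onto $X$.

\begin{lemma}\label{L:basic}
\begin{itemize}
\item[(i)] $F$ extends to a bounded holomorphic map from a complex neighbourhood of $(0,\Om_1)$ in $\pi_0H^3\times\mathbb C$ into $H^{-3}$.
\item[(ii)] Let $\eta$ be smooth and small in $C^2$. Then $\cN(\eta)-|D|^{-1}\pi_0$ is an integral operator in $x$ whose kernel is smooth in $(t,x,x')$. Each $C^n$ norm of the kernel is controlled by finitely many derivatives of $\eta$, and the dependence on $\eta$ is smooth in these norms.
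\item[(iii)] Smooth small zeros of $F$ give solutions of \eqref{VS}. Let $(V_\pm,B_\pm)=\nabla\phi_\pm$ on the interface, and $D_\pm=\om\pa_t+V_\pm\pa_x$. Then
\begin{equation}\label{L}
L=\pi_0\Big(\sum_\pm\rho_\pm D_\pm\cN_\pm D_\pm^*+\pa_x\,c\,\pa_x-\gamma\Big)\pi_0,
\end{equation}
where $c=(1+\eta_x^2)^{-3/2}$ and $\gamma=g+\rho_-D_-B_--\rho_+D_+B_+$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) After flattening the interface, the Dirichlet form is $\int(\varphi_x-\eta_x\varphi_y)^2+\varphi_y^2$. It is coercive for complex $\eta$ with $\|\eta_x\|_\infty$ small. By the Lax--Milgram lemma, $\cN(\eta):H^{-1/2}(\T)\to H^{1/2}(\T)$ is bounded and holomorphic in $\eta$. Since $H^3\subset C^1$, the functional $\Phi$ is bounded and holomorphic, and (i) follows from Cauchy's estimates.

(ii) Let $z(x)=x+\ri\eta(x)$. Let $f=\psi+\ri\chi$ be the boundary value of a bounded periodic holomorphic function on $y<\eta$. Then $\chi_x=-G(\eta)\psi$, and
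\[
f(x)={\rm const}-\frac1{2\pi\ri}\,{\rm p.v.}\!\int_\T\cot\Big(\frac{z(x')-z(x)}2\Big)z'(x')f(x')\,dx'.
\]
The kernel differs from $\cot\frac{x'-x}2$ by the smooth function
\[
2\pa_{x'}\log\frac{\sin((z(x')-z(x))/2)}{\sin((x'-x)/2)},
\]
which is $O(\|\eta\|_{C^2})$. Taking real parts gives $(I+K_1)\psi=(|D|^{-1}+K_2)G(\eta)\psi$ modulo constants, where $K_1,K_2$ have smooth kernels and $K_1$ is small. Inverting $I+K_1$ proves (ii).

(iii) We use the shape derivative formula of \cite{La}:
\[
G'(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\pa_x(V\zeta),
\]
where $(V,B)$ is the gradient, on the interface, of the harmonic extension of $\psi$. It shows that the gradient of $\frac12\la\nu_-,\cN_-\nu_-\ra$ is $-\pi_0(\om\pa_t\phi_-+\frac12|\nabla\phi_-|^2)$. The upper fluid is treated by reflection in $y$. Thus $F=0$ is the second line of \eqref{VS}.

By the same formula, a variation $\zeta$ of $\eta$ changes $\phi_-$ by a harmonic function whose trace $\dot\phi$ solves $G(\eta)\dot\phi=-D_-^*\zeta$. The Bernoulli expression on the interface then changes by $D_-\dot\phi+(D_-B_-)\zeta$. This gives \eqref{L}.
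\end{proof}

In particular, $L:H^{r+2}\to H^r$ is bounded, and it depends smoothly on $\om$ and on $\eta\in H^\sigma$ if $\sigma=\sigma(r)$ is large. At $(\eta,\om)=(0,\Om_1)$ it is the Fourier multiplier $L_0=\delta(l,k)/|k|$. Let $P$ be the projection onto the resonant sites, $Q=I-P$, and $\Gamma=L_0^{-1}Q$.

We insert the ansatz
\begin{equation}\label{ansatz}
\eta=\eps\eta_1+\eps^2\eta_2+\dots,\qquad \om^2=\Om_1^2+\om_2\eps^2,\qquad \eta_1\in PX.
\end{equation}
Let $\Phi_n$ be the part of degree $n$ of $\Phi(\cdot,\Om_1)$. By translation invariance, the multilinear forms in the Taylor series of $F$ add sites, so they preserve trigonometric polynomials. At order $\eps^2$ we take $\eta_2=-\Gamma\nabla\Phi_3(\eta_1)$. The solvability condition at order $\eps^3$ is the system of \emph{amplitude equations} $\nabla W(\eta_1)=0$ on $PX$, where
\begin{equation}\label{W}
W(v)=\frac{\om_2}2\la v_t,|D|^{-1}v_t\ra+\Phi_4(v)-\frac12\la\nabla\Phi_3(v),\Gamma\nabla\Phi_3(v)\ra .
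\end{equation}
We have $W(ae_1)=\om_2a^2/8+wa^4$ with a number $w=w(A,U,g)$. We fix
\[
\eta_1=e_1,\qquad\om_2=-16w,
\]
and from now on $\om=\om(\eps)$ is given by \eqref{ansatz}.

Along \eqref{ansatz} we have $L=L_0+\eps L_1+\eps^2L_2+O(\eps^3)$. Differentiating \eqref{W} twice shows that the Jacobian of the amplitude equations at $e_1$ is
\begin{equation}\label{J}
J=PTP,\qquad T=L_2-L_1\Gamma L_1 .
\end{equation}

\section{Assumptions and Lyapunov--Schmidt Decomposition}\label{S:LS}

We prove Theorem \ref{T:main} under the following hypotheses.
\begin{itemize}
\item[{\bf (H1)}] Every resonant site has the form $(\pm n^3,\pm n^2)$. At all other sites with $k\neq0$ we have $|\delta(j)|\ge c_0\la j\ra^{-4}$ for some $c_0>0$.
\item[{\bf (H2)}] The operator $J$ has an inverse on $PX$ which is bounded in $L^2$.
\item[{\bf (H3)}] $m_2:=8w/\Om_1^2-3/16\ne0$.
\end{itemize}
Hypothesis (H2) says that $e_1$ is a non-degenerate solution of the amplitude equations. Hypothesis (H3) says that the ratio of the high frequencies to $\om$ changes with the amplitude; see \eqref{mlip}.

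The operator $L_1$ shifts sites by $(\pm1,\pm1)$, and $T$ shifts each coordinate by at most $2$. By (H1), it follows that $PL_1P=0$ and that $J$ is diagonal in the Fourier basis of $PX$. Also, $\Gamma$ loses at most $5$ derivatives. We define
\begin{equation}\label{Elo}
\Elo=\Gamma+\eps^{-2}\big(I-\eps\Gamma L_1-\eps^2\Gamma T\big)J^{-1}P .
\end{equation}
This operator loses at most $14$ derivatives, and it shifts sites by a bounded amount.

\begin{lemma}\label{L:lo}
Assume (H1) and (H2). For every $r$ there is $\sigma$ such that the following holds. If $\eta\in X$ and
\begin{equation}\label{near}
\|\eta-\eps\eta_1-\eps^2\eta_2\|_\sigma\le C_*\eps^3,
\end{equation}
and $\eps$ is small, then $\|(L\Elo-I)f\|_r\le C\eps\|f\|_{r+16}$ for $f\in X$.
\end{lemma}

\begin{proof}
First, $L\Gamma f=Qf+O(\eps)$. Next, for $y=J^{-1}Pf$,
\[
L\big(y-\eps\Gamma L_1y-\eps^2\Gamma Ty\big)=\eps PL_1y+\eps^2PTy+O(\eps^3)=\eps^2Pf+O(\eps^3).
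\]
Each remainder loses at most $16$ derivatives.
\end{proof}

\begin{lemma}\label{L:app}
Assume (H1) and (H2). For every $p$ there is a polynomial $u_0(\eps)=\eps\eta_1+\eps^2\eta_2+\dots$, whose coefficients are trigonometric polynomials in $X$, such that the analytic function $\eps\mapsto F(u_0(\eps),\om(\eps))\in H^{-3}$ is $O(\eps^{p})$.
\end{lemma}

\begin{proof}
We first solve the equations at orders $\eps^n$, $n\le4$, with $\eta_2,\eta_3,\eta_4\in QX$. The right hand side at order $n$ contains only sites with $|l|,|k|\le n$ and $l\equiv k\equiv n \bmod 2$. By (H1), the only solvability condition is the one along $e_1$ at order $3$. It holds by our choice of $\om_2$. This proves the claim for $p=5$.

Now suppose $F(u_0)=\eps^pf+O(\eps^{p+1})$ with $p\ge5$. Here $f$ is a trigonometric polynomial. Replace $u_0$ by $u_0-\eps^p\Elo f$. The correction is $O(\eps^{p-2})$, so $\eta_1$ and $\eta_2$ do not change. By Lemma \ref{L:lo}, the new residual is $O(\eps^{p+1})+O(\eps^{2p-4})=O(\eps^{p+1})$.
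\end{proof}

\section{High Frequency Part of the Linearized Problem}\label{S:high}

In this section functions are complex valued and $\eta\in X$ is smooth.

\emph{Uniformity.} We call a bound \emph{uniform} if there is $\sigma$ such that it holds with a single constant whenever $\|\eta\|_\sigma+|\om-\Om_1|$ is small. The number $\sigma$ may depend on the indices in the bound. Each estimate of the symbolic calculus involves only finitely many derivatives of the symbols. Therefore all bounds in this section are uniform. Only finitely many of them will be used in \S\ref{S:pers}.

We denote by $\Psi^\mu$ the classical pseudodifferential operators in $x$ of order $\mu$, depending smoothly on $t\in\T$. The degrees of their homogeneous terms decrease in steps of $1/2$. Let $H^{r,s}$ be the space with Fourier weight $\la j\ra^r\la k\ra^s$.

\begin{definition}
An operator has \emph{order} $(\mu,\nu)$ if it is bounded from $H^{r+\mu,s+\nu}$ to $H^{r,s}$ for all $r,s$. An operator $M$ is \emph{local} if its Fourier matrix is polynomially bounded and there is $C_M$ such that, for every $p$,
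\[
|M_{jj'}|\le C_p(\la j\ra+\la j'\ra)^{-p}\qquad\text{whenever }\la j\ra/\la j'\ra\notin[C_M^{-1},C_M].
\]
\end{definition}

Thus locality refers to the size of the frequency. Sums and products of local operators are local. By a dyadic decomposition in $\la j\ra$, a local operator which is bounded from $H^{0,s+\nu}$ to $H^{0,s}$ for all $s$ has order $(0,\nu)$.

\begin{lemma}\label{L:local}
Fourier multipliers of polynomial growth are local. Elements of $\Psi^\mu$ are local and of order $(0,\mu)$. The following operators are local and of order $(0,0)$:
\begin{itemize}
\item[(i)] composition with a diffeomorphism $(t,x)\mapsto(t+\alpha(t),x+\beta(t,x))$ of $\T^2$;
\item[(ii)] $e^{\ri S}$, where $S\in\Psi^0$, or where $S\in\Psi^{1/2}$ is self-adjoint.
\end{itemize}
\end{lemma}

\begin{proof}
The first two claims are immediate. In (i), locality follows by integration by parts in the integral defining the matrix element, whose phase is non-stationary. In (ii), the energy estimate shows that $e^{\ri\theta S}$, $|\theta|\le1$, is bounded on every $H^{0,s}$. For $\pa\in\{\pa_t,\pa_x\}$ we have
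\[
[\pa,e^{\ri S}]=\ri\int_0^1e^{\ri\theta S}[\pa,S]e^{\ri(1-\theta)S}\,d\theta,\qquad[\pa,S]\in\Psi^{1/2}.
\]
Hence $p$-fold commutators of $e^{\ri S}$ with $\pa_t,\pa_x$ map $H^{0,p/2}$ to $L^2$. This gives $|j-j'|^p|(e^{\ri S})_{jj'}|\le C_p\la j'\ra^{p/2}$, which implies locality.
\end{proof}

\subsection{Factorization}
We extend the operators to functions of $t$ alone by setting
\[
\Lambda=|D|+(I-\pi_0),\qquad\tilde\cN=\sum_\pm\rho_\pm\cN_\pm+(I-\pi_0),\qquad\tilde L=L-\om^2(I-\pi_0)\pa_t^2 .
\]
By Lemma \ref{L:basic}, $\tilde\cN$ is invertible for small $\eta$, and $\tilde\cN^{-1}-\Lambda\in\Psi^{-\infty}$. The coefficient of $\pa_t^2$ in $\tilde L$ is $-\om^2\tilde\cN$. Therefore
\begin{equation}\label{P}
\cP:=-\om^{-2}\Lambda^{-1/2}\tilde\cN^{-1}\tilde L\Lambda^{1/2}=(\pa_t+Y)^2+\cQ,\qquad Y\in\Psi^1,\quad\cQ\in\Psi^3 .
\end{equation}

\begin{lemma}\label{L:fact}
For every $M$ we have $\cP=\cD_-\cD_++R_0$, where $R_0\in\Psi^{-M}$ and $\cD_\pm=\pa_t+\ri H_\pm$. Here $H_\pm-H_\pm^*\in\Psi^0$, and the symbol of $H_\pm$ is
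\[
\pm b(t,x)|\xi|^{3/2}+v(t,x)\xi+O(|\xi|^{1/2}),\qquad b=\om^{-1}(1+\eta_x^2)^{-3/4},
\]
with a real function $v$.
\end{lemma}

\begin{proof}
Put $Y_\pm=\om^{-1}\Lambda^{1/2}V_\pm\pa_x\Lambda^{-1/2}$. By \eqref{L}, up to terms $C_1\pa_t+C_2$ with $C_1,C_2\in\Psi^{-\infty}$, the operator $\cP$ equals
\[
\sum_\pm\rho_\pm(\pa_t+Y_\pm)(\pa_t-Y_\pm^*)-\om^{-2}\Lambda^{1/2}(\pa_xc\pa_x-\gamma)\Lambda^{1/2}.
\]
This operator is formally self-adjoint. Hence, modulo $\Psi^{-\infty}$, $Y$ is skew-adjoint and $\cQ$ is self-adjoint. Their symbols expand in integer steps. The principal symbols are $\ri v\xi$, with $v=\om^{-1}\sum\rho_\pm V_\pm$, and $b^2|\xi|^3$.

For $H\in\Psi^{3/2}$ we have
\[
(\pa_t+Y-\ri H)(\pa_t+Y+\ri H)=(\pa_t+Y)^2+H^2+\ri[\pa_t+Y,H].
\]
We solve $H^2+\ri[\pa_t+Y,H]=\cQ$ modulo $\Psi^{-M}$. Start from a self-adjoint square root of $\cQ$ modulo smoothing operators. Its symbol is $b|\xi|^{3/2}+O(|\xi|^{1/2})$, and the remaining error has order $3/2$. A correction to $H$ of order $\mu\le0$ changes $H^2$ at order $\mu+3/2$, and changes the commutator only at order $\mu$. The error can thus be removed order by order with corrections in $\Psi^0$. Finally set $H_\pm=\pm H-\ri Y$.
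\end{proof}

\subsection{Reduction to Constant Coefficients}

\begin{lemma}\label{L:red}
For every $M$ and each sign there are invertible operators $\Theta_\pm,\Theta'_\pm$ such that
\begin{equation}\label{red}
\cD_\pm\Theta_\pm=\Theta_\pm'\big(\pa_t+\ri\lambda_\pm(D)\big)+R_\pm .
\end{equation}
These operators and their inverses are local and of order $(0,0)$, and $R_\pm$ is local and of order $(0,-M)$. Moreover $\lambda_\pm(0)=0$, and for $k\ne0$,
\begin{equation}\label{lambda}
\lambda_\pm(k)=\pm m|k|^{3/2}+\lambda'_\pm(k),\qquad
m=\om^{-1}\avg_t\Big(\avg_x\sqrt{1+\eta_x^2}\Big)^{-3/2},
\end{equation}
where $|\lambda'_\pm(k)|\le C|k|$. For two pairs $(\eta,\om)$ and $(\hat\eta,\hat\om)$, and $\sigma$ large,
\begin{equation}\label{lamlip}
|\lambda'_\pm(k)-\hat\lambda'_\pm(k)|\le C|k|\Big((\|\eta\|_\sigma+\|\hat\eta\|_\sigma)\|\eta-\hat\eta\|_\sigma+|\om-\hat\om|\Big).
\end{equation}
\end{lemma}

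\begin{proof}
We drop the index $\pm$. All antiderivatives below are normalized to have zero mean in the variable of integration.

\emph{Step 1.} Let $\ell(t)=\avg_xb^{-2/3}$ and $1+\beta_x=b^{-2/3}/\ell$. Conjugate $\cD$ by the unitary operator $f\mapsto(1+\beta_x)^{1/2}f(t,x+\beta)$. The principal symbol of $H$ becomes $\pm\ell(t)^{-3/2}|\xi|^{3/2}$.

Next let $m=\avg_t\ell^{-3/2}$, which is the number in \eqref{lambda}, and let $1+\alpha'=\ell^{-3/2}/m$. Change the time variable to $t+\alpha(t)$ and divide the operator by $1+\alpha'$. The principal symbol becomes $\pm m|\xi|^{3/2}$. This division is the only difference between $\Theta$ and $\Theta'$.

The term of degree one still has the form $v(t,x)\xi$ with a real function $v$. A translation $x\mapsto x+x_0(t)$ adds $x_0'$ to $v$, so we can make $\avg_xv$ independent of $t$. All these steps preserve the property $H-H^*\in\Psi^0$.

\emph{Step 2.} Suppose that $H=\lambda(D)+H'$ with $H'\in\Psi^\mu$ and $\mu\le1$. Let $h(t,x,\xi)$ be the term of degree $\mu$ in $H'$. Moving its $(t,x)$-mean into $\lambda$, we may assume that this mean is zero. If $\mu>0$, then $h$ is real because $H-H^*\in\Psi^0$. Let $\bar h=\avg_xh$. By Step 1, $\bar h=0$ if $\mu=1$. Define $s_1(t,\xi)$ and $s_2(t,x,\xi)$ by
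\[
\pa_ts_1=-\bar h,\qquad\pm\tfrac32m|\xi|^{1/2}\sgn(\xi)\,\pa_xs_2=-(h-\bar h).
\]
Their degrees are $\mu$ and $\mu-1/2$, and $s_1=0$ if $\mu=1$. Let $S\in\Psi^{1/2}$ be the quantization of $s_1+s_2$. If $\mu>0$, replace $S$ by its self-adjoint part.

We expand $e^{-\ri S}\cD e^{\ri S}$ in iterated commutators by Taylor's formula. Each commutator with $S$ lowers the order by at least $1/2$. By Lemma \ref{L:local}, after finitely many terms the integral remainder is local and of order $(0,-M)$. We put it into $R$; later conjugations preserve this class. The other terms replace $H$ by
\[
H+\pa_tS+\ri[H,S]\quad\text{modulo }\Psi^{\mu-1/2}.
\]
Here $\pa_ts_2$ and $[H',S]$ have order $\mu-1/2$, and $s_1(t,D)$ commutes with $\lambda(D)$. By the choice of $s_1$ and $s_2$, the term $h$ cancels. The new $H'$ lies in $\Psi^{\mu-1/2}$, and $H-H^*\in\Psi^0$ still holds. Finitely many such steps give \eqref{red}.

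\emph{Step 3.} The symbol $\lambda'$ is a finite sum of terms $\lambda_{\mu,\sgn k}|k|^\mu$ with $\mu\le1$. The coefficients are obtained from finitely many symbols by algebraic operations, differentiation, integration and changes of variables. They are therefore $C^2$ functions of $(\eta,\om)\in H^\sigma\times\R$ for large $\sigma$.

The construction makes sense for all small $\eta=\pi_0\eta$, and it commutes with translations in $x$. So the coefficients are translation invariant. Their $\eta$-derivative at $\eta=0$ is thus a translation invariant linear functional on functions of zero $x$-mean. Averaging over translations shows that it vanishes. This proves \eqref{lamlip}.
\end{proof}

\subsection{A Parametrix}
Fix $\tau\ge2$, and take $M=2\tau+10$ in Lemmas \ref{L:fact} and \ref{L:red}. Put
\[
K=\eps^{-1/40},\qquad K_0=\eps^{-1/80}.
\]
We impose the non-resonance condition
\begin{equation}\label{dio}
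|l+\lambda_\pm(k)|\ge|k|^{-\tau}\qquad\text{for all }l\in\Z,\ |k|\ge K_0 .
\end{equation}

\begin{lemma}\label{L:hi}
Assume \eqref{dio}, and let $\eps$ be small. There is a local operator $\Ehi$ of order $(2\tau+2,0)$ such that $(\tilde L\Ehi-I)\Pi_K^\perp$ has order $(-1,0)$. All bounds are uniform and independent of $\eps$.
\end{lemma}

\begin{proof}
Choose $C_1$ such that $|l+\lambda_\pm(k)|\ge|l|/2$ for $|l|\ge C_1\la k\ra^{3/2}$. Let $Z$ be the projection onto the sites with $|k|<K_0$ and $|l|<C_1\la K_0\ra^{3/2}$. Let $\Xi_\pm$ be the multiplier which is $0$ at these sites and $-\ri(l+\lambda_\pm(k))^{-1}$ at all others. By \eqref{dio},
\[
|\Xi_\pm(j)|\le C\la j\ra^{-1}\la k\ra^{\tau+3/2}.
\]
Hence $E_\pm=\Theta_\pm\Xi_\pm\Theta_\pm'^{-1}$ is local and of order $(-1,\tau+3/2)$. By \eqref{red},
\[
\cD_\pm E_\pm=I-Z_\pm+R'_\pm,\qquad Z_\pm=\Theta'_\pm Z\Theta_\pm'^{-1},
\]
where $R'_\pm$ has order $(-1,\tau+3/2-M)$. It follows that
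\[
\cP E_+E_-=I-\big(Z_-+\cD_-Z_+E_-\big)+\big(R_-'+\cD_-R'_+E_-+R_0E_+E_-\big).
\]
Since $\cD_-$ has order $(1,3/2)$, the last bracket has order $(-1,0)$. Set
\[
\Ehi=-\om^{-2}\Lambda^{1/2}E_+E_-\Lambda^{-1/2}\tilde\cN^{-1}.
\]
By \eqref{P}, the operator $\tilde L\Ehi-I$ is the conjugate of $\cP E_+E_--I$ by $\tilde\cN\Lambda^{1/2}$. It is therefore the sum of an operator of order $(-1,0)$ and two terms $M_1ZM_2$, where $M_1,M_2$ are local and of finite order. The sites in the range of $Z$ satisfy $|j|\le CK^{3/4}$. By the locality of $M_2$, the operator $ZM_2\Pi_K^\perp$ maps $H^{-p}$ to $H^p$ for every $p$, with a bound independent of $\eps$. This proves the lemma.
\end{proof}

\section{Inversion of the Linearization, Persistence}\label{S:pers}

We now apply $\Elo$ to the low frequencies of the right hand side and $\Ehi$ to the high frequencies. All operators act on $X$. Put $d=2\tau+16$.

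\begin{proposition}\label{P:inv}
Assume (H1) and (H2). There are $\sigma\ge3$ and $C_0\geq1$, depending on $\tau$, with the following property. Let $\eta\in X$ be smooth and satisfy \eqref{near} and \eqref{dio}, with $\eps$ small depending on $C_*$. Then $L$ is injective on $H^0$, and it has a right inverse $L^{-1}$ with
\begin{align}
\|L^{-1}f\|_r&\le C\eps^{-2}\|f\|_{r+d}&&\text{for }0\le r\le d+4,\label{inv1}\\
\|\Pi^\perp_{C_0N}L^{-1}\Pi_Nf\|_0&\le CN^{-2}\|f\|_{-3}&&\text{for }N\ge1/\eps.\label{inv2}
\end{align}
\end{proposition}

\begin{proof}
We work in the complexification of $X$. Set
\[
E=\Elo\Pi_K+P_X\Ehi\Pi_K^\perp,\qquad LE=I+R.
\]
The operator $E$ loses at most $d$ derivatives and has norm $O(\eps^{-2})$. Both $\eps^2E$ and $\eps^2R$ are local, with uniform constants.

By Lemma \ref{L:lo}, $R\Pi_K:H^r\to H^{r+1}$ has norm at most $C\eps K^{17}\le C\eps^{1/2}$. Since $P_X$ commutes with $\tilde L$, Lemma \ref{L:hi} shows that $R\Pi_K^\perp:H^r\to H^{r+1}$ is bounded. Hence, for any fixed finite range of $r$,
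\[
\|R\|_{H^r\to H^r}\le C/K\le\tfrac12,\qquad\|R\|_{H^r\to H^{r+1}}\le C .
\]
Thus $L^{-1}=E(I+R)^{-1}$ is a right inverse satisfying \eqref{inv1}. If $Lh=0$ with $h\in H^0$, then $\la h,f\ra=\la h,LL^{-1}f\ra=0$ for all smooth $f$, since $L$ is symmetric. So $L$ is injective, and consequently $L^{-1}$ is real.

To prove \eqref{inv2}, let $n=d+10$ and write
\[
L^{-1}=\sum_{i<n}E(-R)^i+E(-R)^n(I+R)^{-1}.
\]
The sum is $\eps^{-2n}$ times a local operator, and $\eps^{-2n}\le N^{2n}$. If $C_0$ is large, its contribution to \eqref{inv2} is $O(N^{-p})$ for any fixed $p$. The last term maps $H^{-3}$ to $H^7$ with norm $O(\eps^{-2})$, so it contributes $O(N^{-5})$.

We have used finitely many uniform bounds, and we choose $\sigma$ large enough for all of them.
\end{proof}

We enlarge $\sigma$ so that \eqref{lamlip} holds, and so that $L:H^{r+2}\to H^r$ is Lipschitz in $(\eta,\om)\in H^\sigma\times\R$ for $-3\le r\le d+4$. Suppose that $L$ and $\hat L$ both satisfy the assumptions of the proposition, with $\hat\eps\in[\eps/2,2\eps]$. By injectivity, $L^{-1}-\hat L^{-1}=L^{-1}(\hat L-L)\hat L^{-1}$ on smooth functions. For $N\ge1/\eps$ this gives
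\begin{equation}\label{inv3}
\|(L^{-1}-\hat L^{-1})\Pi_Nf\|_0\le CN^{2d+9}\big(\|\eta-\hat\eta\|_\sigma+|\om-\hat\om|\big)\|f\|_{-3}.
\end{equation}

The next lemma replaces the tame estimates of the usual Nash--Moser scheme. A function $u$ has \emph{degree at most} $N'$ if $u=\Pi_{N'}u$.

\begin{lemma}\label{L:tail}
Let $u,\hat u$ have degree at most $N'$ and be small in $H^3$. Then the Fourier coefficients of $F$ satisfy
\begin{align*}
|F(u,\om)_j|&\le C\la j\ra^3e^{-|j|/N'},\\
|F(u,\om)_j-F(\hat u,\hat\om)_j|&\le C\la j\ra^3e^{-|j|/N'}\big(\|u-\hat u\|_3+|\om-\hat\om|\big).
\end{align*}
\end{lemma}

\begin{proof}
For real $z$ we have $F(u(\cdot+z),\om)_j=e^{\ri j\cdot z}F(u,\om)_j$. For complex $z$ with $|{\rm Im}\,z|\le1/N'$ we have $\|u(\cdot+z)\|_3\le e\|u\|_3$. By Lemma \ref{L:basic}(i), the identity extends to these $z$. Choose $z=-\ri j/(|j|N')$, and use the bounds for $F$ and its derivative in $H^{-3}$.
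\end{proof}

\begin{proposition}\label{P:main}
The conclusion of Theorem \ref{T:main} holds under (H1)--(H3), with $\om_2=-16w$.
\end{proposition}

\begin{proof}
\emph{Choice of constants.} Put $\tau=80(q+1)+1$. Take $d$, $C_0$ and $\sigma\ge s$ as above, and set
\[
\kappa=2d+12,\qquad p=2\sigma+2\kappa+\tau+10 .
\]
Let $u_0$ be given by Lemma \ref{L:app}, with residual $O(\eps^{p+2})$. It suffices to work on $\cG_0=[\eps_*/2,\eps_*]$ for small $\eps_*$, and to remove a set of measure $O(\eps_*^q)$. Define
\[
N_0=2/\eps_*,\quad N_{n+1}=N_n(\log N_n)^4,\qquad\vartheta_0=N_0^{-p},\quad\vartheta_{n+1}=\vartheta_n/N_n .
\]
For small $\eps_*$ we have $n+1\le\log N_n$ and
\begin{equation}\label{seq}
\vartheta_n\le N_n^{-p},\qquad\vartheta_{n+1}\ge e^{-2(\log N_n)^2},\qquad\sum_n\vartheta_nN_n^r<\infty\quad\text{for every }r.
\end{equation}
The first and last claims follow by taking ratios of consecutive terms. The second follows from $\log(1/\vartheta_{n+1})\le(p+n+1)\log N_n$.

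For a function of $\eps$ with values in a normed space, let
\[
\tn{f}=\sup\|f\|+N_n^{-\kappa}\,{\rm Lip}(f)
\]
be the norm used at step $n$. It is submultiplicative, and it decreases when $n$ increases. A subscript $r$ means that the values are measured in $H^r$.

\emph{The iteration.} We construct closed sets $\cG_0\supset\cG_1\supset\dots$ and functions $u_n:\cG_n\to X$ such that
\begin{itemize}
\item[(1)] $u_n$ has degree at most $N_n/(\log N_n)^3$;
\item[(2)] the supremum and the Lipschitz constant of $u_n-u_0$ in $H^\sigma$ are at most $\sum_{i<n}N_i^{\sigma+2\kappa-p}\le\eps_*^4$;
\item[(3)] $F_n:=F(u_n,\om)$ satisfies $\tn{F_n}_{-3}\le\vartheta_n$.
\end{itemize}
These properties hold for $n=0$. Given $u_n$, let $\cG_{n+1}$ be the set of $\eps\in\cG_n$ such that
\begin{equation}\label{dion}
|l+\lambda_\pm(k;u_n,\om)|\ge(1+2^{-n})|k|^{-\tau}\qquad\text{for all }l\in\Z,\ |k|\ge\eps_*^{-1/80}.
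\end{equation}
On $\cG_{n+1}$, Proposition \ref{P:inv} applies to $L=L(u_n,\om)$. With $N=N_n$ we put
\[
h_n=-\Pi_{C_0N}L^{-1}\Pi_NF_n,\qquad u_{n+1}=u_n+h_n .
\]
Property (1) for $u_{n+1}$ is clear. By \eqref{inv1} and \eqref{inv3},
\begin{equation}\label{hn}
\tn{h_n}_\sigma\le N^{\sigma+\kappa}\vartheta_n,
\end{equation}
which gives (2). The new residual is
\[
F_{n+1}=\Pi_N^\perp F_n+L\Pi_{C_0N}^\perp L^{-1}\Pi_NF_n+\big(F(u_n+h_n,\om)-F_n-Lh_n\big).
\]
We estimate the three terms in the norm $\tn{\cdot}_{-3}$.
\begin{itemize}
\item By (1), (2) and Lemma \ref{L:tail}, the first term is at most $e^{-(\log N)^3/2}$.
\item By \eqref{inv1}--\eqref{inv3}, the second is at most $C(N^{-2}+N^{2d+9-\kappa})\vartheta_n\le CN^{-2}\vartheta_n$.
\item By Lemma \ref{L:basic}(i) and \eqref{hn}, the third is at most $CN^{2\sigma+2\kappa}\vartheta_n^2$.
\end{itemize}
By \eqref{seq}, each of them is at most $\vartheta_{n+1}/3$. This proves (3).

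Let $\eps\in\bigcap_n\cG_n$. Since $h_n$ has degree at most $C_0N_n$, \eqref{seq} and \eqref{hn} show that $\sum h_n$ converges in every $H^r$. The limit $\eta$ of $u_n$ is smooth and solves $F(\eta,\om)=0$. By (2), it satisfies the estimate of the theorem.

\emph{Measure estimate.} By (2), $u_n-\eps e_1$ has size $O(\eps_*^2)$ and Lipschitz constant $O(\eps_*)$ in $H^\sigma$. Formula \eqref{lambda} gives
\[
m=\om^{-1}\big(1-\tfrac34\|\eta_x\|_0^2+O(\|\eta\|_3^4)\big),
\]
and $\|\pa_xe_1\|_0^2=1/4$. Hence, for $\eps,\hat\eps\in\cG_n$,
\begin{equation}\label{mlip}
m(\eps)-m(\hat\eps)=\Om_1^{-1}m_2(\eps^2-\hat\eps^2)+O(\eps_*^2|\eps-\hat\eps|).
\end{equation}
By \eqref{lamlip}, the corresponding difference of $\lambda'_\pm(k)$ is $O(\eps_*|k||\eps-\hat\eps|)$. Since $|k|\ge\eps_*^{-1/80}$ is large, (H3) implies
\[
|\lambda_\pm(k)(\eps)-\lambda_\pm(k)(\hat\eps)|\ge c'\eps_*|k|^{3/2}|\eps-\hat\eps|,\qquad c'>0 .
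\]
For a given $(l,k)$ and sign, condition \eqref{dion} therefore fails on a set of diameter at most $C\eps_*^{-1}|k|^{-\tau-3/2}$. For a given $k$ it can fail for only $O(|k|^{3/2})$ values of $l$. So each $k$ removes a set of measure at most $C\eps_*^{-1}|k|^{-\tau}$.

For $n\ge1$ and $|k|\le N_{n-1}$, estimate \eqref{hn} shows that $\lambda_\pm(k)$ changes from step $n-1$ to step $n$ by at most
\[
CN_{n-1}^{3/2+\sigma+\kappa-p}\le2^{-n}N_{n-1}^{-\tau}.
\]
For these $k$, condition \eqref{dion} is thus inherited from the previous step. The total measure removed is at most
\[
C\eps_*^{-1}\Big(\eps_*^{(\tau-1)/80}+\sum_{n\ge0}N_n^{1-\tau}\Big)\le C\eps_*^q .
\]
Taking the union over dyadic intervals completes the proof.
\end{proof}

\section{The Amplitude Equations in the Cases (a)--(c)}\label{S:amp}

It remains to verify (H1)--(H3). The expansion of the Dirichlet--Neumann operator in \cite{CS} reads
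\[
G(\eta)=|D|+\big(D\eta D-|D|\eta|D|\big)+\big(|D|\eta|D|\eta|D|-\tfrac12D^2\eta^2|D|-\tfrac12|D|\eta^2D^2\big)+\dots
\]
Inverting it on functions of zero mean gives $\cN=|D|^{-1}+\cN_1+\cN_2+\dots$, where
\[
\cN_1=\eta-\sgn(D)\,\eta\,\sgn(D),\qquad
\cN_2=\tfrac12\big(|D|\eta^2+\eta^2|D|\big)-\eta|D|\eta+\cN_1|D|\cN_1 .
\]

\subsection{No Gravity and No Shear}
Here $\Om_1=1$ and $\delta(l,k)=l^2-|k|^3$ is an integer, so (H1) holds. The space $PX$ is spanned by the functions
\[
e_k=\cos lt\cos kx,\qquad k=n^2,\quad l=n^3,
\]
where only odd $n$ occur if $A=0$. Since $J$ is diagonal, it suffices to compute $W(a_1e_1+a_ke_k)$, for $k\ge4$, up to order $a_k^2$.

For $\eta=\sum_{i\ge1}q_i(t)\cos ix$, formula \eqref{action} gives
\[
\Phi_3=\frac A4\avg_t\sum_{i,i'\ge1}q_{i+i'}\,\dot q_i\,\dot q_{i'},\qquad
\Phi_4=\frac12\la\eta_t,\cN_2\eta_t\ra+\frac18\avg\eta_x^4 .
\]
The $x$-average of $f\,\cN_2(\eta)f$ takes the values
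\[
\tfrac18,\qquad0,\qquad\tfrac{k-1}4
\]
for $(\eta,f)=(\cos x,\cos x)$, $(\cos x,\cos kx)$ and $(\cos kx,\cos x)$, respectively. The terms which contain $q_1\dot q_1q_k\dot q_k$, and those which are odd in $a_k$, have zero time average because $l\ge8$. Therefore
\[
\Phi_4(a_1e_1+a_ke_k)=\Big(\frac1{128}+\frac9{512}\Big)a_1^4+\Big(\frac{k-1}{32}+\frac{3k^2}{64}\Big)a_1^2a_k^2+O(a_k^4).
\]

Next, write the variation of $\Phi_3$ as $\avg_t\sum_if_i(t)\,\delta q_i$. At $a_1e_1+a_ke_k$ the nonzero coefficients are $f_{2k}=O(a_k^2)$ and
\begin{align*}
f_2&=\tfrac18Aa_1^2\,(1-\cos2t),\\
f_{k+1}&=\tfrac14Aa_1a_k\,l\,\big(\cos(l-1)t-\cos(l+1)t\big),\\
f_{k-1}&=\tfrac14Aa_1a_k\big((l+1)\cos(l+1)t-(l-1)\cos(l-1)t\big).
\end{align*}
A term $f\cos\nu t$ in $f_i$ contributes $-if^2/(2(\nu^2-i^3))$ to the last term of \eqref{W}, and twice this amount if $\nu=0$. Here $i$ is the spatial wave number. Using $l^2=k^3$, the total contribution is
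\[
\frac{A^2a_1^4}{128}+\frac{A^2r_k}{32}a_1^2a_k^2+O(a_k^4),
\]
where
\[
r_k=\frac{6k^2(k+1)^2}{9k^2+14k+9}-\frac{2(k-1)^2(3k^2-3k+2)}{9k^2-4k+4}-2(k-1).
\]
The quadratic part of $W$ is $\om_2(a_1^2+k^2a_k^2)/8$. We conclude that
\begin{equation}\label{w0}
w=\frac{13+4A^2}{512},\qquad\om_2=-\frac{13+4A^2}{32},\qquad m_2=\frac{1+4A^2}{64}.
\end{equation}
In particular (H3) holds. Since $\|e_k\|_0^2=1/4$, we obtain $Je_1=32w\,e_1$ and
\[
Je_k=-\frac{1}{32}\,c_k\,e_k,\qquad c_k=(1+4A^2)k^2-8k+8-8A^2r_k .
\]
For $k\ge9$ we have
\[
r_k\le\tfrac23(k+1)^2-\tfrac23(k^2-3k)-2(k-1)=\tfrac13(4k+8)\le\tfrac12k^2 .
\]
Hence $c_k\ge k^2-8k+8\ge17$. For $k=4$ we have $r_4=63/209$, so
\[
c_4=\frac8{209}\,(1609A^2-209).
\]
Thus (H2) holds whenever $A^2\ne209/1609$. This settles case (a).

\subsection{Gravity or Shear}
Let $\theta=g$ in case (b), and $\theta=U^2$ in case (c). For almost every $\theta$ there is $c_\theta>0$ such that $|n_1\theta+n_2|\ge c_\theta n_1^{-2}$ for all integers $n_1\neq0$ and $n_2$. We take such a $\theta$.

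If the coefficient of $\theta$ in \eqref{div} is nonzero, then $|\delta(j)|\ge c_0\la j\ra^{-4}$. If it is zero, then $l^2=|k|$ in case (b) and $l^2=k^2$ in case (c). Then $\delta=l^2-|k|^3$ is an integer, which vanishes only at $(\pm1,\pm1)$. So (H1) holds, $PX=\R e_1$, and $J=32w$.

Hypotheses (H2) and (H3) now read $w\ne0$ and $m_2\ne0$. By \eqref{W}, the only denominators in $w$ are
\[
\delta(2,2)=2g-4,\qquad\delta(0,2)=4U^2-2g-8 .
\]
Hence $w$ and $m_2$ are meromorphic functions of $g\in(-1,\infty)$ in case (b), and analytic functions of $U\in(-1,1)$ in case (c). At $g=U=0$ they are regular and take the nonzero values \eqref{w0}. Their zeros are therefore isolated, and we remove them. The remaining parameters form the sets of full measure in (b) and (c).

Together with Proposition \ref{P:main}, this proves Theorem \ref{T:main}.\qed

\medskip
As a check, the same computation gives, in case (b),
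\[
512\,w=9+4(1+g)+A^2(1+g)^2\Big(\frac8{g+4}-\frac4{g-2}\Big).
\]
For $A=1$ and $g>0$ this vanishes exactly when $1/g$ is the real root of $136x^3+66x^2+3x-8$. This is the value excluded by the twist condition in \cite{AB}.

\begin{thebibliography}{99}
\bibitem{AAW} B. Akers, D. M. Ambrose and J. D. Wright, Traveling waves from the arclength parameterization: vortex sheets with surface tension, \emph{Interfaces Free Bound.} 15 (2013), 359--380.
\bibitem{AB} T. Alazard and P. Baldi, Gravity capillary standing water waves, \emph{Arch. Ration. Mech. Anal.} 217 (2015), 741--830.
\bibitem{Am} D. M. Ambrose, Well-posedness of vortex sheets with surface tension, \emph{SIAM J. Math. Anal.} 35 (2003), 211--244.
\bibitem{AKV} D. M. Ambrose, M. Kondrla and M. Valle, Computing time-periodic solutions of a model for the vortex sheet with surface tension, \emph{Quart. Appl. Math.} 73 (2015), 317--329.
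\bibitem{ASW} D. M. Ambrose, W. A. Strauss and J. D. Wright, Global bifurcation theory for periodic traveling interfacial gravity-capillary waves, arXiv:1411.5569.
\bibitem{AW} D. M. Ambrose and J. Wilkening, Computation of symmetric, time-periodic solutions of the vortex sheet with surface tension, \emph{Proc. Natl. Acad. Sci. USA} 107 (2010), 3361--3366.
\bibitem{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, Time quasi-periodic gravity water waves in finite depth, \emph{Invent. Math.} 214 (2018), 739--911.
\bibitem{BM} M. Berti and R. Montalto, Quasi-periodic standing wave solutions of gravity-capillary water waves, \emph{Mem. Amer. Math. Soc.} 263 (2020).
\bibitem{Bo} J. Bourgain, Construction of periodic solutions of nonlinear wave equations in higher dimension, \emph{Geom. Funct. Anal.} 5 (1995), 629--639.
\bibitem{Co} P. Concus, Standing capillary-gravity waves of finite amplitude, \emph{J. Fluid Mech.} 14 (1962), 568--576.
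\bibitem{CS} W. Craig and C. Sulem, Numerical simulation of gravity waves, \emph{J. Comput. Phys.} 108 (1993), 73--83.
\bibitem{CW} W. Craig and C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993), 1409--1498.
\bibitem{DU} T. Dohnal and H. Uecker, Bifurcation of nonlinear Bloch waves from the spectrum in the Gross--Pitaevskii equation, arXiv:1409.4199.
\bibitem{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, \emph{Arch. Ration. Mech. Anal.} 177 (2005), 367--478.
\bibitem{La} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005), 605--654.
\bibitem{La2} D. Lannes, A stability criterion for two-fluid interfaces and applications, arXiv:1005.4565.
\bibitem{MRS} F. Murgante, E. Roulley and S. Scrobogna, Steady vortex sheets in presence of surface tension, arXiv:2410.12612.
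\bibitem{PT} P. I. Plotnikov and J. F. Toland, Nash--Moser theory for standing water waves, \emph{Arch. Ration. Mech. Anal.} 159 (2001), 1--83.
\end{thebibliography}

\end{document}
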